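\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title[The singular set in the Gelfand problem]{Symmetry improvement and the singular set of stable solutions of the Gelfand problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the singular set of a stable solution of $-\Delta u=f(u)$ in dimension $n$, with $f$ of exponential type, has locally finite $(n-10)$-dimensional measure. Outside a null subset the blow-up is unique, and the singular points lie on countably many $C^{1,\alpha}$ submanifolds. For $f(u)=e^u$ the exceptional subset has dimension at most $n-11$, and entire stable solutions inherit the rotational symmetry of a cylindrical blow-down.
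\end{abstract}

\maketitle

\section{Introduction}

Stable solutions play a central role in the study of the equation
\begin{equation}\label{eq}
-\Delta u=f(u)\qquad\text{in }\Omega\subset\R^n .
\end{equation}
The main example is the extremal solution of the Gelfand problem $-\Delta u=\lambda f(u)$, $u|_{\partial\Omega}=0$, which is the endpoint of the branch of minimal solutions.

Let us first recall when such solutions can be singular. They are locally bounded if $n\le 9$. This was proved by Crandall--Rabinowitz \cite{CR} for exponential and power-like $f$, and by Cabr\'e--Figalli--Ros-Oton--Serra \cite{CFRS} in general. On the other hand, let $P\subset \R^n$ be an affine subspace of codimension $d\ge10$. By Hardy's inequality,
\begin{equation}\label{cyl}
U_P=-2\log\dist(\cdot,P)+\log(2d-4)
\end{equation}
is a stable solution for $f(u)=e^u$ (cf.\ \cite{JL,BV}). We call it the \emph{cylinder} with axis $P$.

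What singular stable solutions look like is a question going back to Brezis--V\'azquez \cite{BV} and Brezis \cite{Br}. In particular, \cite{BV} asks whether $f'(u)$ behaves like the inverse square of the distance to the singularity; see Villegas \cite{Vi} for radial solutions. For $f(u)=e^u$, K.~Wang \cite{Wa} proved with a monotonicity formula that the singular set has Hausdorff dimension at most $n-10$. Figalli--Franceschini \cite{FF} gave a regularity criterion and dimension bounds for more general $f$. For pure powers, Fu--Wang--Zhang \cite{FWZ} proved rectifiability by the method of Naber--Valtorta \cite{NV}. That method needs a monotonicity formula, and it gives information only almost everywhere. To our knowledge, uniqueness of the blow-up at every cylindrical point and $C^1$ regularity of the set of such points have been open even for $e^u$.

There are two difficulties. Cylinders are limits of smooth stable solutions, so the singular set may have gaps, and Simon's theory \cite{Si93} does not apply. Moreover, for $d=10$ Hardy's inequality holds with no room to spare, and if $n>10$ the cylinder carries non-integrable Jacobi fields. For minimal hypersurfaces with a one-dimensional axis, non-integrable Jacobi fields were treated by Sz\'ekelyhidi \cite{Sz}.

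Throughout, $f\in C^3(I)$, where $I$ is an interval unbounded above, and
\begin{equation}\label{F}
f>0,\qquad f',f'',f'''\ge0,\qquad \lim_{t\to\infty}\frac{f(t)f''(t)}{f'(t)^2}=1 .
\end{equation}
Examples are positive multiples of $e^t$ on $\R$, and of $\cosh t$, $e^{t^2}$, $e^{e^t}$ on $[0,\infty)$. A \emph{stable solution} is an $I$-valued function $u\in H^1_\loc(\Omega)$ with $f(u)\in L^1_\loc(\Omega)$ that solves \eqref{eq} in distributions and satisfies
\begin{equation}\label{stab}
\int f'(u)\varphi^2\le\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\end{equation}
Extremal solutions in smooth bounded domains belong to this class \cite{CFRS}. We write $\Sing u$ for the set of points near which $u$ is not bounded. The rescalings $u_{p,r}$ are defined in \eqref{resc}; for $f(u)=e^u$ they are $u(p+r\,\cdot)+2\log r$. Let $\Sigma^*=\Sigma^*(u)$ be the set of $p\in\Sing u$ for which the whole family $u_{p,r}$ converges, as $r\to0$, to a cylinder whose axis has codimension $10$. Let $T_p$ be the translate of this axis through $p$. Our main result is the following.

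\begin{Th}\label{main}
Let $n\ge10$, let $f$ satisfy \eqref{F}, and let $u$ be a stable solution of \eqref{eq}. Then:
\begin{enumerate}
\item $\Sing u$ has locally finite $\cH^{n-10}$ measure, and $\cH^{n-10}(\Sing u\setminus\Sigma^*)=0$.
\item For every $0<\alpha<2\sqrt5-4$, the set $\Sigma^*$ is covered by countably many $C^{1,\alpha}$ submanifolds of dimension $n-10$.
\item For $p\in\Sigma^*$ and $\sigma>0$, we have $f'(u(q))\dist(q,T_p)^2\to16$ as $q\to p$ in the region $\dist(q,T_p)\ge\sigma|q-p|$.
\end{enumerate}
\end{Th}

In dimension $10$ the singular points are therefore isolated, and $f'(u(q))\sim16|q-p|^{-2}$ at each of them. For the exponential itself we can say more. Put
\[
\alpha_d=\tfrac12\Big(\sqrt{(d-2)^2+16}-(d-2)\Big),\qquad\text{so that }\alpha_{10}=2\sqrt5-4 .
\]

\begin{Th}\label{exp}
Let $u$ be a stable solution of $-\Delta u=e^u$. Suppose that one blow-up of $u$ at $p$ is a cylinder with axis of codimension $d\ge10$. Then it is the only blow-up at $p$. For every $0<\alpha<\alpha_d$, the points near $p$ that have such a blow-up, with the same $d$, lie on a single $C^{1,\alpha}$ submanifold of dimension $n-d$.

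Moreover, for every stable solution of this equation, $\Sing u\setminus\Sigma^*$ has Hausdorff dimension at most $n-11$, and it is empty if $n=10$.
\end{Th}

\begin{Th}\label{entire}
Let $u$ be a stable solution of $-\Delta u=e^u$ in $\R^n$. Suppose that one blow-down of $u$ is a cylinder with axis of codimension $d\ge 10$. Then the blow-down is unique, and $u$ is invariant under the group $O(d)$ of isometries that fix a translate of this axis pointwise. Every stable solution in $\R^{10}$ is radial about some point.
\end{Th}

When $d=n$, statements like Theorem \ref{entire} are traditionally proved by asymptotic expansions and moving planes, as in \cite{Zou}. Its interest lies in the case $d<n$. We do not claim that the singular set fills out the submanifolds above, nor that the H\"older exponents are optimal.

The proofs rest on symmetry improvement. This method originates in the Neck Improvement Theorem of Brendle--Choi \cite{BC}. Zhu \cite{Zhu} extended it to models with several flat directions, and so proved the $SO(2)$ symmetry of noncollapsed translators in $\R^4$. One measures the distance of a solution from being symmetric, rather than its distance from the model. In our problem the non-integrable Jacobi fields are rotation invariant, so this measurement does not see them. Also, \eqref{eq} is exactly rotation invariant, so its lack of scale invariance causes no error term.

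Section \ref{prelim} sets up the rescaling. In Section \ref{improve} we prove the symmetry improvement (Theorem \ref{SI}). The delicate region is the neighborhood of the axis, where we have no description of the solution. In \cite{Zhu} the non-cylindrical region is controlled by a barrier. We use an integral inequality instead (Lemma \ref{cacc}), which comes from stability and the convexity of $f'$. Section \ref{canon} proceeds as follows.
\begin{enumerate}
\item Cylinders are isolated among stable cones. Symmetry improvement reduces this to invariant cones, for which the nonlinear term has a sign.
\item For $e^u$, the monotonicity formula then shows that a point with one cylindrical blow-up is cylindrical at all small scales.
\item Over any range of cylindrical scales, the changes of the axis are geometrically summable. This gives Theorems \ref{exp} and \ref{entire}.
\item For general $f$ a solution may stop being cylindrical. At such a scale its singular set is very small, and a covering argument gives Theorem \ref{main}.
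\end{enumerate}

\section{Preliminary}\label{prelim}

By \eqref{F}, $f'$ is eventually strictly increasing and tends to infinity. For small $r>0$ define $M_r$ by $r^2f'(M_r)=1$, put $\kappa_r=f(M_r)/f'(M_r)$, and let
\begin{equation}\label{resc}
u_{p,r}(X)=\frac{u(p+rX)-M_r}{\kappa_r},\qquad f_r(t)=\frac{f(M_r+\kappa_rt)}{f(M_r)} .
\end{equation}
Then $u_{p,r}$ is a stable solution with nonlinearity $f_r$, and $f_r(0)=f_r'(0)=1$. Rescaling by $r$ and then by $s$ is the same as rescaling by $rs$.

Since $(f/f')'\to0$, we have $\kappa_r=o(M_r)$, and $f_r/f_r'\to1$ locally uniformly as $r\to0$. Hence
\begin{equation}\label{limits}
f_r\to\exp\ \text{ in }C^1_\loc(\R),\qquad \frac{M_{sr}-M_r}{\kappa_r}\to-2\log s,\qquad\frac{\kappa_{sr}}{\kappa_r}\to1,
\end{equation}
locally uniformly in $s>0$. Indeed, the middle quotient is the point $t$ where $f_r'(t)=s^{-2}$, and the last one is $f_r(t)/f_r'(t)$.

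If $f=\exp$, then $f_r=\exp$ for every $r>0$. \emph{In that case all requirements below that a scale be small are void.} A stable solution with $f=\exp$ will be called a \emph{Gelfand solution}.

Stable solutions satisfy $f(u),f'(u)\in L^2_\loc$ and $u\in W^{2,2}_\loc$ (Appendix \ref{appA}). By Fatou's lemma, \eqref{stab} holds for compactly supported $\varphi\in H^1$. The following lemma is proved in Appendix \ref{appB}.

\begin{Lemma}\label{cpt}
Let $r_j\to0$, and let $v_j$ be stable solutions with nonlinearity $f_{r_j}$ in $B_{R_j}$, where $R_j\to R\in(0,\infty]$. Along a subsequence one of the following holds in $B_R$.
\begin{enumerate}
\item[(i)] $v_j\to-\infty$ locally in measure, and each compact set is disjoint from $\Sing v_j$ for large $j$.
\item[(ii)] $v_j\to w$ in $H^1_\loc$ and $f_{r_j}(v_j)\to e^w$ in $L^2_\loc$, where $w$ is a Gelfand solution. The convergence is locally uniform away from $\Sing w$.
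\end{enumerate}
In particular, if $X_j\in\Sing v_j$ and $X_j\to X\in B_R$, then (ii) holds and $X\in\Sing w$. Case (i) also cannot occur for a sequence $w_{0,s_j}$, where $s_j\to\infty$ and $w$ is an entire Gelfand solution.
\end{Lemma}

Convergence of solutions is always meant in the sense of (ii). Blow-ups and blow-downs are subsequential limits of $u_{p,r}$ as $r\to0$ and $r\to\infty$, respectively.

For a Gelfand solution $w$ we have the monotonicity formula (cf.\ \cite{Wa})
\begin{equation}\label{mono}
\begin{gathered}
E(w,p,r)=\int_{B_1}\Big(\tfrac12|\nabla w_{p,r}|^2-e^{w_{p,r}}\Big)+2\int_{\partial B_1}w_{p,r},\\
r\frac{d}{dr}E(w,p,r)=\int_{\partial B_1}(X\cdot\nabla w_{p,r}+2)^2 .
\end{gathered}
\end{equation}
It follows by one integration by parts, since $r\partial_rw_{p,r}=X\cdot\nabla w_{p,r}+2\in H^1(B_1)$. The quantity $E$ is continuous under convergence of solutions. Thus blow-ups and blow-downs of Gelfand solutions are \emph{cones}, meaning entire Gelfand solutions $W$ with $X\cdot\nabla W=-2$.

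The density $\Theta_w(p)=\lim_{r\to0}E(w,p,r)$ is upper semicontinuous in $(w,p)$. It is finite on $\Sing w$ and equals $-\infty$ elsewhere. For entire $w$, the limit of $E(w,p,r)$ as $r\to\infty$ does not depend on $p$, because the blow-downs do not. We write $\Theta_d$ for the density of \eqref{cyl} on its axis.

\begin{Lemma}\label{strat}
A cone that is invariant under translations along a subspace $P$ of codimension $10$ equals $U_P$. The set of singular points of a Gelfand solution at which no blow-up is of this form has dimension at most $n-11$, and is empty if $n=10$.
\end{Lemma}

\begin{proof}
Using wide cutoffs along $P$, we see that the cone descends to a stable solution $-2\log|x|+v(x/|x|)$ on $\R^{10}$. Here $-\Delta_{S^9}v+16=e^v$, so $e^v$ has mean $16$. The sharp radial Hardy constant in $\R^{10}$ is $16$. Hence \eqref{stab} implies
\[
\int_{S^9}|\nabla\psi|^2+(16-e^v)\psi^2\ge0\qquad\text{for all }\psi\in C^\infty(S^9).
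\]
Equality holds for $\psi=1$, and the first variation there gives $e^v=16$.

If $W$ is any cone, then \eqref{mono} gives $\Theta_W(Y)\le\Theta_W(0)$. Equality forces $(X-Y)\cdot\nabla W=-2$, and so $Y\cdot\nabla W=0$. We may therefore apply the Federer--Almgren stratification theorem, in the abstract form of \cite{Wh}, to the function $e^{\Theta_w}$. It states that the singular points at which no blow-up is translation invariant along an $(l+1)$-dimensional subspace form a set of dimension at most $l$. Take $l=n-11$. For $n=10$ the first assertion suffices.
\end{proof}

\section{Symmetry Improvement}\label{improve}

Fix $d$ with $10\le d\le n$, and put $k=n-d$. A \emph{plane} is an affine subspace of dimension $k$, and the axis of a cylinder is always a plane. We write $X=(x,y)\in\R^d\times\R^k$ and
\[
\rho=|x|,\qquad L=\{0\}\times\R^k,\qquad U=U_L .
\]
For a plane $P$, let $\pi_P$ be the orthogonal projection onto $P$, and let $\Pi_P$ be its linear part. Let $\bar u^P$ be the average of $u$ over the group $O(d)$ of isometries fixing $P$ pointwise. We call $u$ \emph{invariant about $P$} if $u=\bar u^P$, and we abbreviate $\bar u=\bar u^L$.

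\begin{Def}
For $B_{4r}(p)\subset\Omega$ and planes $P,P'$ within distance $r$ of $p$, set
\begin{align*}
D(p,r,P)&=r^{-1}\dist(p,P)+\|u_{p,r}-U_{(P-p)/r}\|_{L^2(B_2)},\\
A(p,r,P)&=\kappa_r^{-1}r^{-n/2}\|u-\bar u^P\|_{L^2(B_r(\pi_Pp))},\\
\gap_{p,r}(P,P')&=r^{-1}|\pi_Pp-\pi_{P'}p|+|\Pi_P-\Pi_{P'}| .
\end{align*}
Put $c(p,r)=c_u(p,r)=\min_{P\ni p}D(p,r,P)$. We call $(p,r)$ \emph{$\delta$ cylindrical} if $c(p,r)\le\delta$.
\end{Def}

Thus $D$ measures the distance from a cylinder, and $A$ measures the asymmetry. Both are continuous in their arguments and under convergence of solutions. Since averaging is an orthogonal projection in $L^2$, we have $A\le D$.

\begin{Lemma}\label{axis}
There is $\delta_0\in(0,1)$ with the following property. If $\dist(0,P)\le1$, $\|U-U_P\|_{L^2(B_2)}\le\delta_0$, and $U$ is invariant about $P$ in $B_1(\pi_P0)$, then $P=L$.
\end{Lemma}

\begin{proof}
The map $P\mapsto U_P\in L^2(B_2)$ is continuous and injective on the compact set of planes meeting $\overline B_1$. So $P$ is close to $L$ when $\delta_0$ is small. The nonempty set $L\cap B_1(\pi_P0)$ is the singular set of $U$ in that ball, so it is a union of orbits. The orbit of a point outside $P$ is a sphere in an affine subspace orthogonal to $P$, and such a subspace meets $L$ only once. Hence $L\cap B_1(\pi_P0)\subset P$.
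\end{proof}

The next inequality prevents the asymmetry from concentrating at the axis. It does not assume that $u$ is close to a cylinder. Let $\nabla^S$ be the part of the gradient tangent to the spheres on which $\rho$ and $y$ are constant.

\begin{Lemma}\label{cacc}
Let $u$ be a stable solution in $B_1$, and let $z=u-\bar u$. For every $\varphi\in C_c^\infty(B_1)$ that is invariant about $L$,
\[
(d-1)\int\frac{z^2\varphi^2}{\rho^2}\le\int|\nabla^Sz|^2\varphi^2\le2\int z^2|\nabla\varphi|^2 .
\]
\end{Lemma}

\begin{proof}
The first inequality is the Poincar\'e inequality on spheres. For the second, put $\psi=\varphi z$ and test the equation $-\Delta z=f(u)-\overline{f(u)}$ with $\varphi^2z$. Since $\bar z=0$, we may replace the invariant function $\overline{f(u)}$ by $f(\bar u)$. This gives
\begin{equation}\label{HH}
\begin{split}
\int|\nabla\psi|^2-\int z^2|\nabla\varphi|^2&=\int\psi^2\int_0^1f'(\bar u+tz)\,dt\\
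&\le\frac12\int f'(u)\psi^2+\frac12\int f'(\bar u)\psi^2,
\end{split}
\end{equation}
because $f'$ is convex. By stability, $\int f'(u)\psi^2\le\int|\nabla\psi|^2$.

For the last term let $\psi_*=(\overline{\psi^2})^{1/2}$. This function is invariant, and by Cauchy--Schwarz $|\nabla\psi_*|^2$ is at most the average of $|\partial_\rho\psi|^2+|\nabla_y\psi|^2$. Jensen's inequality and stability give
\[
\int f'(\bar u)\psi^2\le\int\overline{f'(u)}\,\psi^2=\int f'(u)\psi_*^2\le\int|\nabla\psi_*|^2\le\int|\nabla\psi|^2-\int|\nabla^S\psi|^2 .
\]
Insert both bounds in \eqref{HH}, and note that $\nabla^S\psi=\varphi\nabla^Sz$.
\end{proof}

We now turn to the linearized equation on the cylinder. For $N\ge2$ let
\[
\mathcal L_N=\partial_\rho^2+\frac{N-1}{\rho}\partial_\rho+\Delta_y,\qquad dm_N=\rho^{N-1}\,d\rho\,dy .
\]
We use the following theorem of Simon \cite{Si21}, see also \cite[Section 2]{ES}. For $k=0$ it is elementary.

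\medskip
\noindent\textbf{(S)} \emph{Let $N>2$. Suppose that $\mathcal L_Ng=0$ in a half ball $\{\rho>0,\ \rho^2+|y|^2<R^2\}$ and that $\int\rho^{-2}g^2\,dm_N<\infty$. Then, on smaller half balls, $g$ is the sum of a series of homogeneous solutions that are polynomials in $(\rho^2,y)$. The terms of different degrees are orthogonal in $L^2(dm_N)$ on each such half ball.}
\medskip

A polynomial $\sum_i\rho^{2i}g_i(y)$ is a solution exactly when $2(i+1)(2i+N)g_{i+1}=-\Delta_yg_i$ for all $i$. So a polynomial solution is determined by its trace $g(0,y)$, and every polynomial in $y$ is such a trace.

For $l\ge0$, let $\gamma_l$ be the larger root of
\[
\gamma(\gamma+d-2)=l(l+d-2)-2(d-2).
\]
If $Y_l$ is a spherical harmonic of degree $l$ on $S^{d-1}$, then
\begin{equation}\label{sep}
(\Delta+e^U)\big(\rho^{\gamma_l}g(\rho,y)Y_l\big)=\rho^{\gamma_l}Y_l\,\mathcal L_{d+2\gamma_l}\,g .
\end{equation}
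The $\gamma_l$ increase with $l$, and $\gamma_1=-1$, $\gamma_2=\alpha_d\in(0,1)$.

\begin{Lemma}\label{lin}
Suppose that $\Delta z+e^Uz=0$ in $B_1\setminus L$, $\bar z=0$, $\|z\|_{L^2(B_1)}\le1$ and $\int_{B_{3/4}}\rho^{-2}z^2<\infty$. Then there are $b\in\R^d$ and a $d\times k$ matrix $B$ with $|b|+|B|\le C(n)$ such that $z_0=(b+By)\cdot x/\rho^2$ satisfies
\[
\|z-z_0\|_{L^2(B_\theta)}\le(2\theta)^{n/2+\alpha_d}\qquad\text{for }0<\theta\le\tfrac12 .
\]
\end{Lemma}

\begin{proof}
Expand $z$ in spherical harmonics on $S^{d-1}$. Only $l\ge1$ occurs, and by \eqref{sep} the result (S) applies to each coefficient. So $z$ is a sum of homogeneous functions of degrees $\gamma_l+m$, with $l\ge1$ and $m\ge0$, which are orthogonal on balls about the origin.

The terms with $l=1$ and $m\le1$ add up to a function $z_0$ of the stated form, and $\|z_0\|_{L^2(B_{1/2})}\le1$. Every other term has degree at least $\alpha_d$.
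\end{proof}

The following theorem corresponds to the cylindrical improvement theorems of \cite{BC,Zhu}.

\begin{Th}\label{SI}
Let $0<\alpha<\alpha_d$. There are $\theta\in(0,\frac18)$ and $C_1$, depending on $n,d,\alpha$, such that for every $\eta\in(0,\delta_0]$ there is $\delta\in(0,\eta]$, depending also on $f$ and $\eta$, with the following property. Suppose that $r\le\delta$, that $(p,r)$ is $\delta$ cylindrical, and that
\[
D(p,r,P)\le\delta_0,\qquad A(p,r,P)\le\delta .
\]
Then there is a plane $P'$ with $D(p,\theta r,P')\le\eta$ and
\[
\gap_{p,r}(P,P')\le C_1A(p,r,P),\qquad A(p,\theta r,P')\le\theta^\alpha A(p,r,P).
\]
\end{Th}

\begin{proof}
Choose $\theta$ with $2^{n/2+1}\theta^{\alpha_d}<\theta^\alpha$. Consider a sequence $(u_j,p_j,r_j,P_j)$ satisfying the hypotheses with $\delta_j\to0$. It suffices to show that the conclusion holds along a subsequence, with a constant $C_1$ that does not depend on the sequence. Let $v_j=(u_j)_{p_j,r_j}$ and $a_j=A(p_j,r_j,P_j)$. We rescale the planes in the same way, without renaming them.

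\medskip
\noindent\textbf{Step 1:} Normalization.

After rotations, $v_j\to U$ in $L^2(B_2)$. By Lemma \ref{cpt}, the convergence holds in $H^1_\loc(B_2)$ and locally uniformly in $B_2\setminus L$. Any limit of the $P_j$ satisfies the hypotheses of Lemma \ref{axis}, so $P_j\to L$. Applying rigid motions that tend to the identity, we may assume that $P_j=L$ and that the base point is $o_j\to0$, with $\pi_Lo_j=0$. Then
\[
a_j=\|v_j-\bar v_j\|_{L^2(B_1)} .
\]
By \eqref{limits}, any choice of planes $P_j'\to L$ makes $D$ at scale $\theta$ tend to zero. In particular, if $a_j=0$ we can take $P_j'=L$. So assume that $a_j>0$.

\medskip
\noindent\textbf{Step 2:} A subsequence of $z_j=(v_j-\bar v_j)/a_j$ converges strongly in $L^2(B_{1/2})$.

We have
\[
-\Delta z_j=V_jz_j-\overline{V_jz_j},\qquad V_j=\int_0^1f_{r_j}'\big(\bar v_j+t(v_j-\bar v_j)\big)\,dt,
\]
and $V_j\to e^U$ locally uniformly in $B_1\setminus L$. By interior estimates, a subsequence of $z_j$ converges in $L^2_\loc(B_1\setminus L)$ to a function $z$ with $\bar z=0$ and $\Delta z+e^Uz=0$.

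Lemma \ref{cacc} gives $\int_{B_{3/4}}\rho^{-2}z_j^2\le C(n)$. So the integral of $z_j^2$ over $B_{1/2}\cap\{\rho<\sigma\}$ is at most $C\sigma^2$, and the convergence is strong in $L^2(B_{1/2})$. Moreover, $z$ satisfies the hypotheses of Lemma \ref{lin}.

\medskip
\noindent\textbf{Step 3:} Moving the axis.

Take $b,B,z_0$ from Lemma \ref{lin}. The Killing field $K(x,y)=\frac12(b+By,\,-B^Tx)$ satisfies $-K\cdot\nabla U=z_0$. Let $\Phi_t$ be its flow, and put $P_j'=\Phi_{a_j}(L)$. The gap between $L$ and $P_j'$ is at most $C(n)a_j$, and this fixes $C_1$.

The function $\bar v_j\circ\Phi_{-a_j}$ is invariant about $P_j'$. Since $\bar v_j\to U$ strongly in $H^1(B_1)$,
\[
\frac{\bar v_j\circ\Phi_{-a_j}-\bar v_j}{a_j}=-\int_0^1(K\cdot\nabla\bar v_j)\circ\Phi_{-ta_j}\,dt\ \longrightarrow\ z_0\qquad\text{in }L^2(B_{1/2}).
\]
Hence $(v_j-\bar v_j\circ\Phi_{-a_j})/a_j\to z-z_0$ in $L^2(B_{1/2})$.

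On the ball $B_\theta(\pi_{P_j'}o_j)$, the average of $v_j$ about $P_j'$ is the best $L^2$ approximation of $v_j$ by functions invariant about $P_j'$. The centers of these balls tend to $0$, and $\kappa_{\theta r_j}/\kappa_{r_j}\to1$. Therefore
\[
\limsup_{j\to\infty}\frac{A(p_j,\theta r_j,P_j')}{a_j}\le\theta^{-n/2}\|z-z_0\|_{L^2(B_\theta)}\le2^{n/2+1}\theta^{\alpha_d}<\theta^\alpha .\qedhere
\]
\end{proof}

\begin{Cor}\label{iter}
Let $p,r$ and $P=P_0$ satisfy the hypotheses of Theorem \ref{SI}. Put $r_i=\theta^ir$ and $a=A(p,r,P_0)$. Suppose that $(p,s)$ is $\delta$ cylindrical for all $s\in(\tau,r]$, where $\tau\ge0$. Then for all $i\ge1$ with $r_i\ge\tau$ there are planes $P_i$ with
\begin{equation}\label{it1}
D(p,r_i,P_i)\le\eta,\qquad A(p,r_i,P_i)\le\theta^{i\alpha}a,\qquad\gap_{p,r_{i-1}}(P_{i-1},P_i)\le C\theta^{i\alpha}a .
\end{equation}
If $\tau=0$, the $P_i$ converge to a plane $T\ni p$, and
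\begin{equation}\label{it2}
\gap_{p,r_i}(P_i,T)\le C\theta^{i\alpha}a\qquad\text{for all }i\ge0 .
\end{equation}
In that case every subsequential limit $w$ of $u_{p,r_i}$ is invariant about $T-p$ in $B_1$, and $\|w-U_{T-p}\|_{L^2(B_2)}\le\eta$. Here $C=C(n,d,\alpha)$.
\end{Cor}

\begin{proof}
Apply Theorem \ref{SI} inductively and sum the geometric series. The limit plane contains $p$ because $\dist(p,P_i)\le r_i$. By \eqref{it2} we have $(P_i-p)/r_i\to T-p$, so the last assertion follows from \eqref{it1}.
\end{proof}

\section{Canonical neighborhoods and the proof of the main theorem}\label{canon}

We first show that cylinders are isolated among cones.

\begin{Lemma}\label{rigid}
There is $\delta_1>0$ such that every cone $W$ with $c_W(0,1)\le\delta_1$ is a cylinder.
\end{Lemma}

\begin{proof}
Suppose that $W_j$ are cones, none of them a cylinder, with $c_{W_j}(0,1)\to0$. Apply Corollary \ref{iter} at the origin with $\tau=0$, starting from a plane that realizes $c_{W_j}(0,1)$. Since $W_j$ is its own blow-up, it is invariant about a plane through $0$. The gap between this plane and the initial one tends to zero. After rotations, $W_j$ is therefore invariant about $L$, and $W_j\to U$.

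Let $\zeta_j=U-W_j$, which is invariant and homogeneous of degree $0$, and let $\varepsilon_j=\|\zeta_j\|_{L^2(B_1)}>0$. Put
\[
\beta=-\gamma_0,\qquad N=d-2\beta,\qquad g_j=\rho^\beta\zeta_j/\varepsilon_j .
\]
Here $\beta$ is the smaller root of $\beta(d-2-\beta)=2(d-2)$. Thus $(\beta,N)=(4,2)$ if $d=10$, and $(\beta,N)=(3,5)$ if $d=11$. If $d\ge12$, then $2<\beta<3$ and $N>2$. The function $g_j$ is homogeneous of degree $\beta$, and \eqref{sep} gives
\begin{equation}\label{mu}
\mathcal L_Ng_j=\mu_j:=\varepsilon_j^{-1}\rho^\beta e^U\big(e^{-\zeta_j}-1+\zeta_j\big)\ge0\qquad\text{for }\rho>0 .
\end{equation}

\medskip
\noindent\textbf{Step 1:} A subsequence of $g_j$ converges to a nonzero polynomial solution.

Let $\varphi$ be an invariant cutoff function. Test $-\Delta\zeta_j=e^U-e^{W_j}$ with $\varphi^2\zeta_j$, use convexity as in \eqref{HH}, and use the stability of $W_j$. The result is
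\[
\int|\nabla(\varphi\zeta_j)|^2-e^U(\varphi\zeta_j)^2\le2\int\zeta_j^2|\nabla\varphi|^2 .
\]
For invariant $\psi\in C_c^\infty(\R^n\setminus L)$ and $G=\rho^\beta\psi$, integration by parts gives
\begin{gather*}
\int|\nabla\psi|^2-e^U\psi^2=|S^{d-1}|\int|\nabla G|^2dm_N,\qquad\int\psi^2=|S^{d-1}|\int G^2dm_N,\\
(N-1)\int\frac{G^2}{\rho}\,dm_N\le2\int|G||\nabla G|\,dm_N,\\
(N-2)^2\int\frac{G^2}{\rho^2}\,dm_N\le4\int|\nabla G|^2dm_N .
\end{gather*}
By density these relations hold for $\psi=\varphi\zeta_j$; the last one is needed only when $N>2$. So $g_j$ is bounded in $H^1_\loc(dm_N)$, and $g_j^2\,dm_N$ does not concentrate at $\rho=0$.

Away from $L$, the function $\zeta_j$ solves a linear equation $\Delta\zeta_j+V_j\zeta_j=0$, where $V_j\to e^U$ locally uniformly. Hence a subsequence of $g_j$ converges, locally uniformly in $\{\rho>0\}$ and in $L^2_\loc(dm_N)$, to a solution $g\not\equiv0$ of $\mathcal L_Ng=0$. This solution is homogeneous of degree $\beta$.

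If $N>2$, then $g$ is a polynomial in $(\rho^2,y)$ by (S). This is impossible for $d\ge12$, as $\beta$ is not an integer.

For $d=10,11$ we regard $g_j$ and $g$ as $H^1_\loc$ functions on $\R^N\times\R^k$, on which $\mathcal L_N$ is the Laplacian. The set $\{\rho=0\}$ has zero capacity. So $g$ is harmonic, and it is a polynomial in $(\rho^2,y)$ for $N=2$ as well. In the same way, cutting off near $\{\rho=0\}$ and using $\mu_j\ge0$, we see that $\mu_j\in L^1_\loc$ and that $\Delta g_j=\mu_j$ on all of $\R^{N+k}$.

It remains to show that $g(0,y)\equiv0$, since this implies $g\equiv0$. For $k=0$ this follows from homogeneity, so let $k\ge1$.

\medskip
\noindent\textbf{Step 2:} The case $d=10$.

Let $h$ be the harmonic quartic polynomial in $(\rho^2,y)$ with $h(0,y)=|y|^4$. Let $\chi\ge0$ be a nonzero smooth radial function on $\R^{2+k}$ supported in an annulus. Since $g_j$ and $h$ are homogeneous of the same degree, the field $h\nabla g_j-g_j\nabla h$ is tangent to the spheres about the origin. Therefore
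\[
\int\chi h\mu_j=-\int\nabla\chi\cdot(h\nabla g_j-g_j\nabla h)=0 .
\]
Choose $\sigma>0$ such that $h$ has a positive lower bound on $\{\rho\le\sigma\}\cap\operatorname{supp}\chi$. On the rest of the support we have $|\zeta_j|\le C\varepsilon_j$, so $\mu_j\le C\varepsilon_j$ there. As $\mu_j\ge0$, it follows that
\[
\int_{\{\rho\le\sigma\}}\chi\,\frac{\mu_j}{\varepsilon_j}\le C .
\]
By \eqref{mu}, $\mu_j/\varepsilon_j\to8\rho^{-6}g^2$ pointwise in $\{\rho>0\}$. Fatou's lemma gives
\[
\int_{\{\rho\le\sigma\}}\chi\,g^2\rho^{-5}\,d\rho\,dy<\infty .
\]
This forces $g(0,y)\equiv0$.

\medskip
\noindent\textbf{Step 3:} The case $d=11$.

Fix $j$ and $Y=(0,y)$. We have $\zeta_j(Y+sX)=U(X)-(W_j)_{Y,s}(X)$. By Appendix \ref{appA}, the negative part of this function is bounded in $L^2(B_1)$, uniformly in $s$. So the mean of the negative part of $g_j$ over $B_s(Y)\subset\R^{5+k}$ is at most $Cs^3/\varepsilon_j$, which tends to zero with $s$.

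Since $g_j$ is subharmonic, its mean over $B_s(Y)$ is nondecreasing in $s$. Hence this mean is nonnegative for every $s$. Letting $j\to\infty$ gives $g(0,y)\ge0$. But $g(0,\cdot)$ is a homogeneous cubic, so it vanishes.
\end{proof}

\begin{Lemma}\label{nbhd}
For every $\delta>0$ there is $\delta'>0$ such that the following holds for Gelfand solutions $w$. If $(p,r)$ is $\delta'$ cylindrical and $\Theta_w(p)\ge\Theta_d$, then $(p,s)$ is $\delta$ cylindrical for all $s\in(0,r]$.
\end{Lemma}

\begin{proof}
We may assume that $\delta\le\delta_1$. If the lemma fails, there are solutions $w_j$ and scales $s_j\le1$ such that
\[
w_j\to U\ \text{ in }B_2,\qquad \Theta_{w_j}(0)\ge\Theta_d,\qquad c_{w_j}(0,s_j)=\delta .
\]
Necessarily $s_j\to0$. By \eqref{mono}, $E(w_j,0,s)\to\Theta_d$ uniformly in $s\in(0,1]$. So a subsequence of $(w_j)_{0,s_j}$ converges to a cone $W$ with $c_W(0,1)=\delta$. This contradicts Lemma \ref{rigid}.
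\end{proof}

We return to general $f$ and describe the singular set over a range of cylindrical scales.

\begin{Lemma}\label{struct}
Let $0<\alpha<\alpha_d$. There is $\delta\in(0,\delta_1]$, depending on $n,d,\alpha,f$, such that the following holds for $r\le\delta$.
\begin{enumerate}
\item Let $p,q\in\Sing u$ with $0<|p-q|\le r/2$. Suppose that $(p,s)$ is $\delta$ cylindrical for $|p-q|\le s\le r$, and let $P_0\ni p$ realize $c(p,r)$. Then $\dist(q,P_0)\le|p-q|/10$.
\item Let $Z_r$ be the set of $p$ such that $(p,s)$ is $\delta$ cylindrical for all $s\in(0,r]$. For $p\in Z_r$, the family $u_{p,s}$ converges to a cylinder as $s\to0$. Near each of its points, $Z_r$ is contained in a $k$-dimensional $C^{1,\alpha}$ submanifold.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma \ref{cpt}, if solutions converge to a cylinder, then their singular points converge to its axis. So we can fix $\eta\le\min\{\delta_0,\theta/100\}$ such that for $s\le\eta$,
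\begin{equation}\label{near}
D(p,s,P)\le\eta,\ \ q\in\Sing u\cap\overline B_{s/2}(p)\quad\Longrightarrow\quad D(q,\tfrac s2,P)\le\min\{\delta_0,\tfrac{\theta}{100}\}.
\end{equation}
Take $\delta$ from Theorem \ref{SI}. Decrease it so that $\delta\le\delta_1$, and so that the gaps in \eqref{it1} add up to at most $1/100$ whenever $a\le\delta$. In both parts we apply Corollary \ref{iter} at $p$, starting from a plane $P_0$ that realizes $c(p,r)$.

\medskip
\noindent\textbf{Step 1:} Proof of (1).

Choose $i$ with
\begin{equation}\label{choosei}
\theta r_i<2|p-q|\le r_i .
\end{equation}
By \eqref{it1} and \eqref{near}, both $p$ and $q$ are within $\theta r_i/100\le|p-q|/50$ of $P_i$. Since $|\Pi_{P_i}-\Pi_{P_0}|\le1/100$, the claim follows.

\medskip
\noindent\textbf{Step 2:} Uniqueness of the blow-up.

Let $p\in Z_r$. The means of $u$ over $B_s(p)$ are $M_s+O(\kappa_s)$, so $p$ is singular. Any blow-up $w$ at $p$ satisfies $c_w(0,s)\le\delta_1$ for all $s>0$. By Lemma \ref{rigid}, the blow-ups of $w$ at $0$ and its blow-downs are cylinders. Hence $E(w,0,\cdot)\equiv\Theta_d$, and $w$ is itself a cylinder.

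Let $T$ be the limit plane in Corollary \ref{iter}. By the last assertion of that corollary and Lemma \ref{axis}, every limit of $u_{p,r_i}$ equals $U_{T-p}$. Any other blow-up is a rescaling of such a limit. So $u_{p,s}\to U_{T-p}$. In particular $T$ does not depend on the scale and the plane from which the iteration starts, and we call it $T_p$.

\medskip
\noindent\textbf{Step 3:} H\"older continuity of $T_p$.

Let $p,q\in Z_r$ be distinct, with $|p-q|/r$ small, and choose $i$ by \eqref{choosei}. Since $B_{r_i/2}(\pi_{P_i}q)\subset B_{r_i}(\pi_{P_i}p)$, we have
\[
A(q,r_i/2,P_i)\le CA(p,r_i,P_i)\le C\theta^{i\alpha}\delta\le\delta .
\]
Also $D(q,r_i/2,P_i)\le\delta_0$ by \eqref{near}. We can thus apply Corollary \ref{iter} at $q$, starting from the scale $r_i/2$ and the plane $P_i$. By Step 2 the limit plane is $T_q$. Using \eqref{it2} at both points, we obtain
\[
\gap_{p,r_i}(P_i,T_p)+\gap_{q,r_i/2}(P_i,T_q)\le C\theta^{i\alpha}.
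\]
Consequently
\[
|\Pi_{T_p}-\Pi_{T_q}|\le Cr^{-\alpha}|p-q|^\alpha,\qquad\dist(q,T_p)\le Cr^{-\alpha}|p-q|^{1+\alpha}.
\]
So near $p$ the set $Z_r$ is a graph over a subset of $T_p$, and the planes $T_q$ define a Whitney jet of class $C^{1,\alpha}$ on that subset. Whitney's extension theorem \cite[Chapter VI]{St} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exp}]
Take $\delta$ from Lemma \ref{struct} and $\delta'$ from Lemma \ref{nbhd}. Choose $r$ with $c(p,r)<\delta'$. Then $c(q,r)<\delta'$ for all $q$ near $p$. If such a point $q$ has a cylindrical blow-up of codimension $d$, then $\Theta_u(q)=\Theta_d$, so $q\in Z_r$ by Lemma \ref{nbhd}. The first part of the theorem now follows from Lemma \ref{struct}(2).

In particular, $\Sigma^*$ contains every point that has one cylindrical blow-up of codimension $10$. The second part therefore follows from Lemma \ref{strat}.
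\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
The function $c(0,R)$ is continuous, and its lower limit as $R\to\infty$ is zero. All blow-downs are cones, so by Lemma \ref{rigid} it has no limit point in $(0,\delta_1]$. Hence $c(0,R)\to0$.

Fix $\alpha$, and take $\delta$ from Theorem \ref{SI} with $\eta=\delta_0$. Choose $R_0$ such that $(0,R)$ is $\delta$ cylindrical for all $R\ge R_0$, and put $R_i=\theta^{-i}R_0$. Applying Corollary \ref{iter} from the scale $R_j$, we obtain planes $P^j_i$, $0\le i\le j$, with
\[
D(0,R_i,P_i^j)\le\delta_0,\qquad A(0,R_i,P^j_i)\le\theta^{(j-i)\alpha}\delta,
\]
and with $\gap_{0,R_i}(P^j_i,P^j_{i-1})\le C\theta^{(j-i)\alpha}$ for $i\ge1$.

Along a subsequence $P^j_0$ converges to a plane $P$. Then $P^j_i\to P$ for each fixed $i$. Thus $A(0,R_i,P)=0$ for all $i$, and $u$ is invariant about $P$. Moreover $D(0,R_i,P)\le\delta_0$. By Lemma \ref{axis}, every limit of $u_{0,R_i}$ is the cylinder whose axis is the parallel to $P$ through $0$. Hence so is every blow-down.

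If $n=10$, the hypothesis holds with $d=10$ by Lemmas \ref{cpt} and \ref{strat}.
\end{proof}

From now on $d=10$ and $k=n-10$. For general $f$ we have no analogue of Lemma \ref{nbhd}, and the following covering lemma takes its place.

\begin{Lemma}\label{cover}
For every compact $\mathcal K\subset\Omega$ there are $r_0,C_0>0$ with the following property. If $p\in\mathcal K\cap\Sing u$ and $r\le r_0$, then there is an at most countable family of balls $\overline B_{s_i}(q_i)$, centered on $\Sing u\cap\overline B_r(p)$, such that $\sum_is_i^k\le r^k/2$ and the set
\[
\big(\Sing u\cap\overline B_r(p)\big)\setminus\bigcup_i\overline B_{s_i}(q_i)
\]
is contained in $\Sigma^*$ and has $\cH^k$ measure at most $C_0r^k$.
\end{Lemma}

When $k=0$, a bound $\sum_i s_i^k<1$ means that the family is empty.

\begin{proof}
Suppose that the conclusion fails for $(p_j,r_j)$ with $C_0=j$, where $r_j\to0$. By Lemma \ref{cpt} we may assume that $v_j=u_{p_j,r_j}$ converges to an entire Gelfand solution $w$. Fix $\alpha$, and take $\delta$ from Lemma \ref{struct}. We construct the required covering for $\Sing v_j\cap\overline B_1$ when $j$ is large.

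\medskip
\noindent\textbf{Step 1:} The stopping scale.

By Theorem \ref{exp}, $\Sing w\setminus\Sigma^*(w)$ is $\cH^k$-null. Cover it by a countable family $\mathcal B$ of open balls whose radii $t_i$ satisfy $\sum_i(2t_i)^k\le1/4$. Let $S$ and $S_j$ be the parts of $\Sing w\cap\overline B_1$ and $\Sing v_j\cap\overline B_1$ that are not covered by $\mathcal B$. Then $S$ is a compact subset of $\Sigma^*(w)$, and every limit of points $X_j\in S_j$ lies in $S$.

By Lemma \ref{nbhd} and the compactness of $S$, there is $s_0\in(0,1)$ such that $c_w(X,s)\le\delta/2$ for all $X\in S$ and $s\le s_0$. For large $j$ and $X\in S_j$ we may therefore define
\[
\tau_j(X)=\inf\{\tau\in(0,s_0]:\ c_{v_j}(X,s)\le\delta\text{ for all }s\in[\tau,s_0]\},
\]
and we have $\sup_{S_j}\tau_j\to0$. Points with $\tau_j=0$ belong to $\Sigma^*(v_j)$ by Lemma \ref{struct}(2). If $\tau_j(X)>0$, then $c_{v_j}(X,\tau_j(X))=\delta$ by continuity.

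By Vitali's lemma, choose disjoint balls $B_{\tau_j(X)}(X)$, $X\in\mathcal V_j$, whose fivefold enlargements cover $\{\tau_j>0\}$.

\medskip
\noindent\textbf{Step 2:} There is $\Lambda$, independent of $j$, such that
\begin{equation}\label{pack}
\cH^k(\{\tau_j=0\})+\sum_{X\in\mathcal V_j}\tau_j(X)^k\le\Lambda .
\end{equation}

For $X\in S_j$ let $P_X$ realize $c_{v_j}(X,s_0)$. Split $S_j$ into at most $C(n,s_0)$ sets of diameter at most $s_0/2$, such that on each set $\Pi_{P_X}$ is within $1/10$ of a fixed orthogonal projection $\Pi$ of rank $k$. Suppose that $X,X'$ lie in the same set and $|X-X'|\ge\tau_j(X)$. Then Lemma \ref{struct}(1), applied to $u$ at the scale $s_0r_j$, gives
\[
|\Pi(X-X')|\ge\tfrac12|X-X'| .
\]
So within each set, $\Pi$ is bi-Lipschitz on $\{\tau_j=0\}$, and the $k$-dimensional balls of radius $\tau_j(X)/2$ about $\Pi X$, $X\in\mathcal V_j$, are disjoint. This proves \eqref{pack}.

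\medskip
\noindent\textbf{Step 3:} Let $\varepsilon>0$. For large $j$ and every $X\in\mathcal V_j$, the set $\Sing v_j\cap\overline B_{5\tau_j(X)}(X)$ is covered by finitely many balls whose radii $t_i$ satisfy $\sum_i(2t_i)^k\le\varepsilon\,\tau_j(X)^k$.

Suppose that this fails at points $X_j$ along a subsequence. We may assume that the rescalings of $v_j$ at $(X_j,\tau_j(X_j))$ converge to an entire Gelfand solution $\tilde w$. By Step 1,
\[
0\in\Sing\tilde w,\qquad c_{\tilde w}(0,1)=\delta,\qquad c_{\tilde w}(0,s)\le\delta\ \text{ for all }s\ge1 .
\]
By Lemma \ref{rigid} the blow-downs of $\tilde w$ are cylinders. Hence $E(\tilde w,Y,s)\le\Theta_{10}$ for all $Y$ and $s$.

If there were a point $Y\in\Sigma^*(\tilde w)$, then $E(\tilde w,Y,\cdot)$ would be constant, and $\tilde w$ would be a cylinder. Its axis would contain the singular point $0$, contradicting $c_{\tilde w}(0,1)=\delta$. So $\Sigma^*(\tilde w)$ is empty, and $\cH^k(\Sing\tilde w)=0$ by Theorem \ref{exp}.

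The compact set $\Sing\tilde w\cap\overline B_5$ is therefore covered by finitely many open balls with $\sum_i(2t_i)^k\le\varepsilon$. By Lemma \ref{cpt}, for large $j$ the same balls cover the singular points in $\overline B_5$ of the rescaled solutions. This is a contradiction.

\medskip
\noindent\textbf{Step 4:} Conclusion.

Take $\varepsilon=1/(4\Lambda)$. Collect the balls of $\mathcal B$ and those from Step 3. Discard any that miss $\Sing v_j\cap\overline B_1$, and replace each of the others by a closed ball of twice the radius centered on that set. The $k$-th powers of the new radii add up to at most $1/2$. The uncovered part of $\Sing v_j\cap\overline B_1$ lies in $\{\tau_j=0\}\subset\Sigma^*(v_j)$ and has measure at most $\Lambda$. For large $j$ this contradicts the choice of $(p_j,r_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $k=0$, assertion (1) is Lemma \ref{cover} itself. Let $k\ge1$. Fix $p\in\Sing u$, a compact neighborhood $\mathcal K$ of $p$, and a small $r$. Apply Lemma \ref{cover} to $\overline B_r(p)$, then to each of the resulting balls, and so on. The radii decrease by at least the factor $2^{-1/k}$ at each stage, so all centers stay in $\mathcal K$.

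The balls of the $m$-th generation satisfy $\sum_i s_i^k\le2^{-m}r^k$. So the points that lie in a ball of every generation form an $\cH^k$-null set. Every other point of $\Sing u\cap\overline B_r(p)$ is left uncovered at some stage, and hence belongs to $\Sigma^*$. These points have total measure at most $\sum_{m\ge0}C_02^{-m}r^k$. This proves (1).

For (2), note that $\Sigma^*$ is contained in the union of the sets $Z_{1/m}$ over large integers $m$, and apply Lemma \ref{struct}(2).

For (3), Lemma \ref{cpt} and \eqref{limits} give
\[
r^2f'(u(p+rX))=f_r'(u_{p,r}(X))\longrightarrow\frac{16}{\dist(X,T_p-p)^2}\qquad\text{as }r\to0,
\]
uniformly on $\{|X|=1,\ \dist(X,T_p-p)\ge\sigma\}$.
\end{proof}

\appendix

\section{Integral estimate}\label{appA}

We adapt the argument of Crandall--Rabinowitz \cite{CR} and Farina \cite{Fa} to weak solutions. Let $F=f_r$, with $r$ so small that $|FF''/F'^2-1|\le1/10$ on $[0,\infty)$. On that half line,
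\[
F^{9/10}\le F'\le F^{11/10},\qquad F(t)\ge1+t,\qquad|(F/F')'|\le1/10,
\]
while $F,F'\le1$ for $t\le0$. Let $v$ be a stable solution with nonlinearity $F$ in $B_R$. We show that for $R'<R$,
\begin{equation}\label{Lp}
\|F(v)\|_{L^{5/2}(B_{R'})}+\|F'(v)\|_{L^{9/4}(B_{R'})}\le C(n,R,R').
\end{equation}

Fix $T>0$. Let $\xi=1$ on $(-\infty,0]$ and $\xi=F$ on $[0,T]$, and continue $\xi$ by its tangent line for $t\ge T$. Let $\omega(t)=\int_{-\infty}^t\xi'^2$. Both functions are Lipschitz, and $\omega\le\xi\xi'$ because $\xi$ is convex. We claim that
\begin{equation}\label{35}
F\omega\le\tfrac35F'\xi^2 .
\end{equation}
This is trivial for $t\le0$. On $[0,T]$ we have $(FF')'\ge\frac53F'^2$, so $\omega\le\frac35FF'$. For $t=T+\sigma F(T)/F'(T)$ with $\sigma\ge0$, it follows that
\[
\frac{F\omega}{F'\xi^2}\le\frac{(1+\sigma/10)(3/5+\sigma)}{(1+\sigma)^2}\le\frac35 .
\]

Now insert $\xi(v)\varphi$ in \eqref{stab}, and test the equation with $\omega(v)\varphi^2$. The latter is justified by truncation and monotone convergence. For any $\varepsilon>0$ we get
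\begin{align*}
\int F'\xi^2\varphi^2&\le(1+\varepsilon)\int\xi'^2|\nabla v|^2\varphi^2+C_\varepsilon\int\xi^2|\nabla\varphi|^2,\\
(1-\varepsilon)\int\xi'^2|\nabla v|^2\varphi^2&\le\int F\omega\varphi^2+C_\varepsilon\int\xi^2|\nabla\varphi|^2 .
\end{align*}
All these integrals are finite, since $\xi(v)\in H^1_\loc$. By \eqref{35}, $\int F'\xi^2\varphi^2\le C\int\xi^2|\nabla\varphi|^2$.

Take $\varphi=\chi^5$, where $\chi$ is a cutoff function equal to $1$ on $B_{R'}$. Since $\xi^{1/2}\le1+F'$,
\[
\int\xi^{5/2}\chi^{10}\le C\int\xi^2\chi^8\le C\Big(\int\xi^{5/2}\chi^{10}\Big)^{4/5}.
\]
Letting $T\to\infty$ bounds the first term of \eqref{Lp}. The bound for the second follows from $F'\le1+F^{11/10}$.

\section{Compactness}\label{appB}

We prove Lemma \ref{cpt}. For related regularity criteria see \cite{Wa,FF}.

\medskip
\noindent\textbf{Step 1:} The alternative.

On $B_{R'}$, $R'<R$, write $v_j=a_j+b_j$, where $b_j$ is harmonic and $a_j\ge0$ vanishes on the boundary. By \eqref{Lp}, $a_j$ is bounded in $W^{2,2}$. Since $b_j\le v_j\le f_{r_j}(v_j)$, the $b_j$ are locally uniformly bounded above. By Harnack's inequality, a subsequence of $b_j$ either tends to $-\infty$ locally uniformly or converges smoothly on compact sets. Take a diagonal subsequence as $R'\to R$.

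In the first case $v_j\to-\infty$ locally in measure. By monotonicity, \eqref{limits} and \eqref{Lp}, both $f_{r_j}(v_j)$ and $f'_{r_j}(v_j)$ tend to $0$ in $L^2_\loc$. In the second case we may assume that $v_j\to w$ in $H^1_\loc$ and almost everywhere. Then both $f_{r_j}(v_j)$ and $f'_{r_j}(v_j)$ tend to $e^w$ in $L^2_\loc$, so $w$ is a Gelfand solution.

\medskip
\noindent\textbf{Step 2:} Very negative means persist at smaller scales.

Let $u$ be any stable solution. For $B_{2s}(q)\subset\Omega$, let $m(q,s)$ be the mean of $u_{q,s}$ over $B_1$. Given $\varepsilon>0$, Step 1 provides $T_0$ such that, for small $s$,
\begin{equation}\label{small}
m(q,s)\le-T_0\quad\Longrightarrow\quad\|f_s(u_{q,s})\|_{L^2(B_1)}+\|f_s'(u_{q,s})\|_{L^2(B_1)}\le\varepsilon .
\end{equation}
The means of a function $v$ over $B_{1/2}$ and $B_1$ differ by at most $C(n)\|\Delta v\|_{L^1(B_1)}$. Take $\varepsilon$ small and fix $T\ge T_0$. If $m(q,s)\le-T$, then the mean of $u_{q,s}$ over $B_{1/2}$ is at most $-T+\frac12$. By \eqref{limits}, for $s$ small depending on $T$,
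\begin{equation}\label{persist}
m(q,s/2)\le-T+\tfrac12-2\log2+o(1)\le-T .
\end{equation}

This proves the last assertion of Lemma \ref{cpt}. Indeed, if $m(0,s_j)\to-\infty$ with $s_j\to\infty$ for an entire Gelfand solution, then \eqref{persist} would make $m(0,\cdot)$ unbounded below on $[1,2]$.

\medskip
\noindent\textbf{Step 3:} A regularity criterion.

Suppose that $s$ is small, $B_{4s}(p)\subset\Omega$, and $m(q,s)\le-T_0$ for all $q\in B_s(p)$. Put $v=u_{p,s}$ and $V=f_s'(v)\mathbf 1_{B_1}$. By \eqref{small} and \eqref{persist},
\[
t^{4-n}\int_{B_t(X)}V^2\le C(n)\varepsilon^2\qquad\text{for all balls }B_t(X)\subset\R^n .
\]
The Fefferman--Phong inequality \cite{Fe,CF} states that such a bound implies $\int V\varphi^2\le C(n)\varepsilon\int|\nabla\varphi|^2$ for all $\varphi\in H^1(\R^n)$.

For small $e\in\R^n$, the difference $\psi=v(\cdot+e)-v$ solves $-\Delta\psi=\tilde V\psi$ in $B_{3/4}$, where $0\le\tilde V\le V+V(\cdot+e)$. Test this equation with truncations of $|\psi|^{2a-2}\psi\varphi^2$, for $1\le a\le n$. If $\varepsilon=\varepsilon(n)$ is small, the term containing $\tilde V$ is absorbed by the gradient term. Finitely many steps of Moser's iteration then give $\|\psi\|_{L^{2n}(B_{1/4})}\le C\|\psi\|_{L^2(B_{3/4})}$. Dividing by $|e|$ and letting $e\to0$, we obtain
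\begin{equation}\label{reg}
\|\nabla v\|_{L^{2n}(B_{1/4})}\le C(n)\|\nabla v\|_{L^2(B_1)} .
\end{equation}
In particular $p$ is a regular point.

\medskip
\noindent\textbf{Step 4:} Conclusion.

In the first case of Step 1, the means of $v_j$ over balls of a fixed radius tend to $-\infty$, locally uniformly in the center. So Step 3 applies on any given compact set once $j$ is large.

In the second case, let $X\notin\Sing w$. Choose $s$ so small that $w+2\log s\le-T_0-1$ on $B_{4s}(X)\Subset B_R$. For large $j$, Step 3 applies to $v_j$ at $(X,s)$. By \eqref{reg}, the $v_j$ are uniformly H\"older continuous near $X$, and hence converge uniformly there. \qed

\end{document}
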